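# Central and local limit theorems at the critical point for a branching random walk with a random environment in time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a branching random walk whose reproduction law is sampled independently at each generation. We describe the distribution of its particles near the front, where the additive martingale tends to zero and the known expansions give no information. We find the Seneta–Heyde norming of this martingale, and we prove central and local limit theorems for the critical Gibbs measure. In contrast with a constant environment, the norming generically has log-normal fluctuations and the limit law is random: it is the endpoint law of a Brownian meander above an independent Brownian wall. We deduce that the centred maximum converges to a randomly shifted Gumbel law. Beyond the critical point, we obtain a stable limit for the partition function, with Poisson–Dirichlet weights. The main tool is a cross-ratio inequality for Brownian motion killed at an arbitrary continuous wall.

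## 1. Introduction

The study of the spatial distribution of a branching random walk goes back to a conjecture of Harris (1963, [16]), settled by Asmussen and Kaplan (1976, [3]) and, more generally, by Biggins (1990, [6]). For a random environment in time, Gao, Liu and Wang (2014, [14]) proved the central limit theorem. Gao and Liu (2016, [12]; 2018, [13]) found its expansions of orders one, two and three. In a constant environment, Grübel and Kabluchko (2017, [15]) obtained expansions for exponentially tilted profiles.

In all these results the leading coefficient is the limit of an additive martingale. That limit vanishes at the critical tilt, which is the one that governs the front of the population. This leads to the question: how are the particles distributed there?

For a constant environment the answer is known. Aïdékon and Shi (2014, [2]) proved that the critical martingale is of exact order $n^{-1/2}$. Madaule (2016, [22]) showed that the critical Gibbs measure is described by the Brownian meander. Aïdékon (2013, [1]) proved convergence in law of the maximum. The frozen phase predicted by Derrida and Spohn [11] was described in [5, 23, 24].

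Much less is known in a random environment. Mallein and Miłoś (2018, [25]; 2019, [26]) discovered that the relevant random walk must stay above a wall that is as rough as the walk itself, and they found the logarithmic correction of the maximum. Kriechbaum (2024, [20]) proved tightness of the centred maximum in a model with Gaussian displacements. Hong and Liang [17] studied the derivative martingale when the wall is flat. With a rough wall, the usual derivative martingale and the Wiener–Hopf factorisation are not available. To our knowledge, the limit theorems of the preceding paragraph were all open in that case.

The aim of this article is to prove them. Two of the answers differ from the classical ones: no deterministic norming exists, and the limit in the central limit theorem remains random.

Section 2 states the results, and Section 3 collects preliminary estimates. Section 4 treats the random walk killed at the wall. The theorems on the particles are proved in Section 5. The fluctuations of the norming are studied in Section 6.

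## 2. Main results

### 2.1. Description of the model

Let $\xi=(\xi_n)_{n\ge0}$ be i.i.d., each $\xi_n$ being the law of a finite point process on $\mathbb R$. We start with one particle at $0$. Given $\xi$, the particles reproduce independently, and the displacements of the children of a particle of generation $n$ have law $\xi_n$. In the model of [13], these displacements are i.i.d. and independent of their number.

Write $\mathbb P_\xi$ for the quenched law, $\mathbb P$ for the annealed law, and $T$ for the shift of $\xi$. Let $\mathbb T_n$ be generation $n$, $S_u$ the position of $u$, and $u_j$ its ancestor in generation $j$. Let $\mathscr F_n$ be the history up to generation $n$ and $\mathcal S$ the survival event. Set $Z_n=\sum_{u\in\mathbb T_n}\delta_{S_u}$ and $M_n=\max_{u\in\mathbb T_n}S_u$.

Fix $\theta>0$ such that $m(\xi_0)=\mathbb E_\xi\sum_{u\in\mathbb T_1}e^{\theta S_u}\in(0,\infty)$ a.s. Define
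$$\Pi_n=m(\xi_0)\cdots m(\xi_{n-1}),\qquad V(u)=\ln\Pi_n-\theta S_u\quad(u\in\mathbb T_n),$$
$$W_n(g)=\sum_{u\in\mathbb T_n}e^{-V(u)}g(V(u)).$$
Then $W_n=W_n(1)$ is the additive martingale. Its maximal inequality gives $\mathbb P_\xi(\inf_uV(u)<-L)\le e^{-L}$.

Under $\mathbb P_\xi$, let $X_0,X_1,\dots$ be independent with $\mathbb E_\xi g(X_j)=\mathbb E_{T^j\xi}W_1(g)$, and put $Y_n=X_0+\dots+X_{n-1}$. The many-to-one formula reads
$$\mathbb E_\xi\sum_{u\in\mathbb T_n}e^{-V(u)}F(V(u_0),\dots,V(u_n))=\mathbb E_\xi F(Y_0,\dots,Y_n).\tag{2.1}$$

We assume throughout that, for some $\alpha\in(1,2]$,
$$\mathbb EX_0=0,\qquad\sigma^2:=\mathbb E\operatorname{Var}_\xi X_0>0,\qquad\mathbb E|X_0|^j<\infty\ \ (j\ge1),\qquad\mathbb EW_1^\alpha<\infty.\tag{2.2}$$
The first condition says that $\theta$ is critical. The local results also need Cramér's condition:
$$\mathbb P\Big(\limsup_{|t|\to\infty}|\mathbb E_\xi e^{itX_0}|<1\Big)>0.\tag{2.3}$$
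For the model of [13], this is equivalent to the Cramér condition imposed there on the moving law.

Put $\sigma_e^2=\operatorname{Var}(\mathbb E_\xi X_0)$. The case $\sigma_e>0$ is the typical one. For example, with i.i.d. standard Gaussian displacements it occurs as soon as the mean number of children is random.

### 2.2. The main results

By the Komlós–Major–Tusnády theorem, the space of environments can be enlarged to carry a Brownian motion $\omega$ of variance $\sigma_e^2$ such that
$$\mathbb E_\xi Y_n=\omega_n+o(n^{1/4})\quad\text{a.s.}\tag{2.4}$$
We regard $\omega$ as part of the environment. Under $\mathbb P_\xi$, let $B$ be a standard Brownian motion, and set
$$U_t=\sigma B_t+\omega_t,\qquad p_t=\mathbb P_\xi(1+U_r\ge0\text{ for all }r\le t).$$
Let $\nu_t$ be the law of $1+U_t$ conditioned on this event, and let $\rho_t$ be its density.

Mallein and Miłoś [25, Theorem 1.1] proved that
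$$p_t=t^{-\gamma+o(1)}\quad\text{a.s.},\tag{2.5}$$
where $\gamma$ depends only on $\sigma_e/\sigma$. Moreover $\gamma=1/2$ if $\sigma_e=0$, and $\gamma>1/2$ otherwise.

The norming sequence will be
$$\pi_n=\mathbb E_\xi\exp\Big(\min_{0\le j\le n}Y_j\Big).$$

**Theorem 2.1 (The norming and the limit shape).**

1. Almost surely, $\pi_n/p_n$ converges in $(0,\infty)$. In particular $\pi_n=n^{-\gamma+o(1)}$.
2. If $\sigma_e>0$, then $(\ln\pi_n+\gamma\ln n)/\sqrt{\ln n}$ converges in law to a nondegenerate centred Gaussian variable.
3. The density $y\mapsto\sqrt n\,\rho_n(y\sqrt n)$ converges in law in $L^1(0,\infty)$. The limit is the Rayleigh density if $\sigma_e=0$, and is not deterministic if $\sigma_e>0$.

For $g:\mathbb R\to\mathbb R$, let $\|g\|$ be $\sup|g|$ plus the total variation of $g$. When (2.3) holds we use a smaller norm, in which the total variation is replaced by the largest variation over an interval of length one. The symbols $o_P$ and $O_P$ refer to $\mathbb P_\xi$.

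**Theorem 2.2 (Seneta–Heyde norming and central limit theorem).** There are a constant $c>0$ and a finite random variable $D\ge0$, with $\{D>0\}=\mathcal S$ a.s., such that the following holds. For almost every environment, all $L>0$, all $n\ge1$ and all $g$,
$$\mathbb E_\xi\Big[\Big|\frac{W_n(g)}{\pi_n}-D\,\nu_n(g)\Big|;\ \inf_uV(u)\ge-L\Big]\le K_{\xi,L}\|g\|\,n^{-c}.\tag{2.6}$$
In particular $W_n/\pi_n\to D$ in $\mathbb P_\xi$-probability, and on $\mathcal S$, for every $t>0$,
$$\frac1{W_n}\sum_{u\in\mathbb T_n}e^{-V(u)}\mathbf 1_{\{V(u)\le t\sqrt n\}}=\nu_n([0,t\sqrt n])+O_P(n^{-c}).$$

If $\sigma_e>0$, the annealed fluctuations of $\ln W_n$ are therefore of order $\sqrt{\ln n}$, which rules out a deterministic norming. Almost sure convergence of $W_n/\pi_n$ fails already in a constant environment [2].

**Theorem 2.3 (Local limit theorem).** Assume (2.3). Let $g$ have bounded variation and satisfy $|g(y)|\le Ce^{-|y|}$. For almost every environment and every sequence with $\liminf x_n/\sqrt n>0$,
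$$W_n(g(\cdot-x_n))=\pi_n\Big(D\rho_n(x_n)\int g+o_P(n^{-1/2})\Big).$$
In particular, taking $g(y)=e^y\mathbf 1_{\{y\le0\}}$,
$$Z_n\big([\theta^{-1}(\ln\Pi_n-x_n),\infty)\big)=e^{x_n}\pi_n\big(D\rho_n(x_n)+o_P(n^{-1/2})\big).$$

**Theorem 2.4 (The extremal particles).** Assume (2.3). Let $f:\mathbb R\to[0,\infty]$ be nonincreasing and not identically zero, with $1-e^{-f(x)}\le Ce^{-x}$. There are numbers $y_n=y_n(\xi,f)$ such that, for every $y\in\mathbb R$,
$$\mathbb E_\xi\exp\Big(-\sum_{u\in\mathbb T_n}f(V(u)-y_n-y)\Big)\longrightarrow\mathbb E_\xi\exp(-e^yD)\quad\text{in }\mathbb P\text{-probability}.$$

The choice $f=\infty\cdot\mathbf 1_{(-\infty,0]}$ gives the law of the maximum.

**Corollary 2.5 (The maximum).** Assume (2.3). There are numbers $y_n=y_n(\xi)$ such that, for every $x$,
$$\mathbb P_\xi(\theta M_n-\ln\Pi_n+y_n<x)\longrightarrow\mathbb E_\xi\exp(-De^{-x})\quad\text{in }\mathbb P\text{-probability}.$$
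Hence the centred maximum also converges in law under $\mathbb P(\cdot\mid\mathcal S)$.

**Corollary 2.6 (Beyond the critical point).** Assume (2.3) and let $b>1$.

1. For suitable $y_n(\xi)$, the variable $e^{by_n}\sum_{u\in\mathbb T_n}e^{-bV(u)}$ converges in law under $\mathbb P$ to $D^b\zeta$. Here $\zeta$ is independent of $D$ and $\mathbb Ee^{-t\zeta}=\exp(-t^{1/b})$.
2. Give $u\in\mathbb T_n$ a probability proportional to $e^{b\theta S_u}$. Group the particles by their ancestor in generation $k_n$, where $k_n\to\infty$ and $k_n\le\sqrt n$. Under $\mathbb P(\cdot\mid\mathcal S)$, the ranked masses of the groups converge to the Poisson–Dirichlet law $\mathrm{PD}(1/b,0)$.

**Remark 2.7.** Our centring $y_n$ is defined implicitly, as a quantile. For the maximum, the result of [26] gives $y_n\sim(2\gamma+\frac12)\ln n$ in probability under the hypotheses of that paper. We do not prove that Theorem 2.4 holds for almost every environment, and we have not tried to optimise the moment conditions.

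Several ideas in the proofs come from earlier work:

- The coupling with a Brownian motion above a Brownian wall is from [25].
- Constructing a harmonic function along times $s,s^{1+\varepsilon},\dots$ follows Denisov and Wachtel [10].
- The truncation of the martingale by a barrier is from [7, 2]. Boutaud and Maillard [9] obtain the Seneta–Heyde norming by conditioning on an early generation.
- Reading the random shift from an intermediate generation goes back to Lalley and Sellke [21].

Two further steps handle the random environment. Lemma 3.3 shows that the killed heat kernel is almost of rank one over long times, however rough the wall. A pigeonhole argument in Section 5.3 then derives Theorem 2.4 from (2.6), without any fine analysis of the last generations.

From now on the environment is fixed outside a null set, unless stated otherwise. The constant $K$, and the constants in $O(\cdot)$, may depend on it and on the fixed parameters. A quantity is *negligible* if it is $O(n^{-j})$ for every $j$, where $n$ is the time scale under consideration.

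## 3. Preliminary results

### 3.1. Gaussian approximation

**Lemma 3.1.** Let $\eta>0$. Outside an event of negligible $\mathbb P_\xi$-probability,
$$|Y_j-Y_i|\le n^\eta\sqrt{j-i}\quad(i<j\le n),\qquad|U_t-U_s|\le n^\eta\sqrt{1+t-s}\quad(s<t\le n).$$
Also $\mathbb E_\xi|Y_n|^j\le Kn^{j/2+\eta}$ for each $j>0$. Finally, $Y$ and $B$ can be coupled so that $\mathbb P_\xi(\sup_{t\le n}|Y_{\lfloor t\rfloor}-U_t|>n^{1/3})$ is negligible.

*Proof.* Under $\mathbb P$, $Y$ is a centred random walk with all moments and $U$ is a Brownian motion. So the annealed probabilities of the exceptional events are negligible, and so is $\mathbb E[|Y_n|^j;|Y_n|>n^{1/2+\eta/j}]$. Markov's inequality and the Borel–Cantelli lemma give the quenched statements.

For the coupling, use Skorokhod's embedding to write $Y_i-\mathbb E_\xi Y_i=\sigma B_{\tau_i}$. The increments of $(\tau_i)$ are independent, and their $j$-th moments are at most $C_j\mathbb E_\xi|X_i|^{2j}$. Moreover $\mathbb E_\xi\tau_i=i+o(i^{0.55})$. By Rosenthal's inequality, $\max_{i\le n}|\tau_i-i|\le n^{0.6}$ outside an event of negligible probability. The modulus of continuity of $B$ and (2.4) complete the proof. ∎

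We use the Edgeworth expansion of Bai and Zhao [4]; see [13, Lemma 3.1] with $k=3$. Let $\zeta_1,\dots,\zeta_\ell$ be independent and centred, with characteristic functions $v_j$. Put $s^2=\sum\mathbb E\zeta_j^2$ and $\delta=s^2/(12\sum\mathbb E|\zeta_j|^3)$. With $\Phi$ the standard normal distribution function,
$$\begin{aligned}&\Big|\mathbb P\Big(\sum\zeta_j\le sx\Big)-\Phi(x)+\frac{\sum\mathbb E\zeta_j^3}{6s^3}(x^2-1)\Phi'(x)\Big|\\&\qquad\le\frac C{(1+|x|)^4}\Big[\frac{\sum\mathbb E\zeta_j^4}{s^4}+\ell^6\Big(\sup_{|t|\ge\delta}\frac1\ell\sum|v_j(t)|+\frac1{2\ell}\Big)^\ell\Big].\end{aligned}\tag{3.1}$$

**Lemma 3.2.** Let $n^{0.8}\le\ell\le n$, and let $\varphi$ be the density of $U_n-U_{n-\ell}$. Put $d(g)=|\mathbb E_\xi g(Y_n-Y_{n-\ell})-\int g\varphi|$. Then $d(g)\le Kn^{-1/10}\|g\|$. Under (2.3) we also have
$$d(g)\le K\ell^{-1/2}n^{-1/10}\Big(\int|g|+\int|dg|\Big).$$

*Proof.* The sum of a square-integrable function of $\xi_j$ over $n-\ell\le j<n$ differs from its mean by $o(n^{0.6})$. Apply this to the moments of $X_j$ and to $\sup_{|t|\ge\delta'}|\mathbb E_\xi e^{itX_j}|$, for fixed small $\delta'>0$. Under (2.3), it shows that the right side of (3.1) is $O(\ell^{-1}(1+|x|)^{-4})$.

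After integration by parts, this remainder contributes at most $K\min(\ell^{-1/2}\|g\|,\ell^{-1}\int|dg|)$. By (2.4), the Edgeworth density differs from $\varphi$ by $O(n^{-1/10})$ in $L^1$, and by $O(\ell^{-1/2}n^{-1/10})$ uniformly. This proves both bounds.

Without (2.3), $\|g\|$ controls the total variation, and the Berry–Esseen theorem replaces (3.1). ∎

### 3.2. Brownian motion above an arbitrary wall

Start from $x$ at time $s$, follow the increments of $U$, and kill the path when it becomes negative. Let $\kappa_{s,t}(x,y)$ be the transition density and $R_{s,t}$ the corresponding operator. Let $q_{s,t}=R_{s,t}1$ be the survival probability, which is nondecreasing in $x$.

The density $\kappa_{s,t}(x,y)$ is the free Gaussian density times the probability $\psi(x,y)$ that the bridge survives. The function $\psi$ is nondecreasing in each variable, and positive for $x,y>0$.

**Lemma 3.3.** For every continuous $\omega$, and for $0\le x\le x'$ and $0\le y\le y'$, the kernel $\kappa=\kappa_{s,t}$ satisfies
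$$\kappa(x,y')\kappa(x',y)\le\kappa(x,y)\kappa(x',y')\le\exp\Big(\frac{(x'-x)(y'-y)}{\sigma^2(t-s)}\Big)\kappa(x,y')\kappa(x',y).$$

*Proof.* Call $H\ge0$ log-supermodular if $H(z)H(z')\le H(z\wedge z')H(z\vee z')$. This property is preserved by products and by integration of some of the variables (Karlin and Rinott [19]). It suffices to treat killing at finitely many times $s<r_1<\dots<r_j=t$, and then to refine the partition.

In that case $\kappa(x,y)$ is an integral over $y_1,\dots,y_{j-1}$, with $y_0=x$ and $y_j=y$. The integrand is a product of Gaussian densities in $y_i-y_{i-1}$ and of indicators $\mathbf 1_{\{y_i\ge0\}}$. Each factor is log-supermodular, which gives the first inequality.

The bridge from $x$ to $y$ is the bridge from $0$ to $y$ plus the function $x(t-r)/(t-s)$. So, up to a positive factor depending only on $y$, $\psi(x,y)$ is the same integral with $y_0=0$ and with the indicators $\mathbf 1_{\{y_i\ge-x(t-r_i)/(t-s)\}}$. Now each factor is log-supermodular in $(-x,y_1,\dots,y_j)$. Hence
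$$\psi(x,y)\psi(x',y')\le\psi(x,y')\psi(x',y).$$
The exponential in the statement is the cross-ratio of the free Gaussian densities. ∎

For $x>0$ let $\nu_t^{s,x}(dy)=\kappa_{s,t}(x,y)\,dy/q_{s,t}(x)$, so that $\nu_t=\nu_t^{0,1}$. Lemma 3.3 says that, for $x\le x'$,
$$\ln\frac{d\nu_t^{s,x'}}{d\nu_t^{s,x}}\ \text{ is nondecreasing and Lipschitz with constant }\ \frac{x'-x}{\sigma^2(t-s)}.\tag{3.2}$$
Consequently $\ln(\kappa(x,y)/\kappa(x,1))$ converges locally uniformly as $x\downarrow0$. For $x\le1$, the ratio is dominated by a multiple of the integrable function $e^{Cy}\kappa(1,y)$.

Thus $\nu_t^{s,x}$ converges in total variation to a law $\nu_t^{s,0}$, the endpoint law of the meander, and (3.2) extends to $x=0$. Each of these laws has a nondecreasing density with respect to the corresponding free Gaussian law. It therefore dominates that law stochastically.

We shall also use the following estimates, for fixed $\eta>0$ and $a\in\mathbb R$:
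$$\nu_n((n^{1/2+\eta},\infty))\text{ is negligible},\qquad\sup\rho_n\le n^{-1/2+o(1)},\qquad\int|\rho_n(\cdot+a)-\rho_n|=O(n^{-0.4}).\tag{3.3}$$
The first follows from (2.5) and Lemma 3.1. The second follows from $\rho_n\le Kn^{-1/2}p_{n/2}/p_n$. For the third, take $a>0$. Monotonicity of $\psi$ gives $\rho_n(y+a)\ge(1-Kn^{-0.4})\rho_n(y)$ for $y\le n^{0.6}$, and both densities have mass one.

### 3.3. A concentration estimate

**Lemma 3.4.** Let $\Sigma=\sum_{u\in\mathbb T_n}e^{-V(u)}F(V(u_0),\dots,V(u_n))$. Suppose that $|F|\le1$, and that $F$ vanishes unless $V(u_j)\ge b$ for $k\le j<n$. Then
$$\mathbb E_\xi\big|\Sigma-\mathbb E_\xi(\Sigma\mid\mathscr F_k)\big|^\alpha\le Kn\,e^{-(\alpha-1)b}.$$

*Proof.* The increment of $\mathbb E_\xi(\Sigma\mid\mathscr F_j)$ from $j$ to $j+1$ has the form
$$\sum_{v\in\mathbb T_j}e^{-V(v)}\mathbf 1_{\{V(v)\ge b\}}\big(\zeta_v-\mathbb E_\xi(\zeta_v\mid\mathscr F_j)\big).$$
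The $\zeta_v$ are conditionally independent, and $|\zeta_v|$ is bounded by the copy of $W_1$ attached to $v$. Apply the von Bahr–Esseen inequality over $j$ and then over $v$. This gives the bound $Ce^{-(\alpha-1)b}\sum_{j<n}\mathbb E_{T^j\xi}W_1^\alpha$. The last sum is $O(n)$ by the law of large numbers. ∎

## 4. The random walk killed at the wall

For $k\le n$ define
$$Q_{k,n}g(x)=\mathbb E_\xi\big[g(x+Y_n-Y_k);\ x+Y_j-Y_k\ge0\text{ for }k\le j\le n\big].$$
We first treat a single block of time.

**Lemma 4.1.** Fix $\varepsilon\in(0,1/300)$. Let $s$ be a large power of $2$, and let $t$ be an integer with $s^{1+\varepsilon/2}\le t\le s^{1+3\varepsilon}$. Uniformly in $0\le x\le s^{1/2+\varepsilon/16}$ and in $g\ge0$,
$$Q_{s,t}g(x)=\big(1+O(s^{-\varepsilon/8})\big)\,q_{s,t}(x)\,\nu_t(g)+O(s^{-1/100})\|g\|.$$

*Proof.* We may assume $\|g\|=1$.

**Step 1.** We show that $Q_{s,t}g(x)=R_{s,t}g(x)+O(s^{-1/100})$. Put
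$$\ell=\lfloor s^{0.9}\rfloor,\qquad t'=t-\ell,\qquad\Delta=s^{0.4},\qquad\bar g(y)=\mathbb E_\xi g(y+U_t-U_{t'}).$$
By Lemma 3.1, the walk and the Brownian path started from $(s,x)$ stay within $\Delta$ of each other, up to a negligible probability.

For $y\ge s^{0.47}$, killing during $[t',t]$ has negligible probability. So by Lemma 3.2, both $Q_{t',t}g(y)$ and $R_{t',t}g(y)$ equal $\bar g(y)+O(s^{-1/10})$. Either process lies in $[0,s^{0.47}]$ at time $t'$ with probability $O(s^{-0.03})$, by the bound on the Gaussian density and the coupling.

Since $\bar g$ is Lipschitz with constant $K\ell^{-1/2}$, the coupling gives
$$|Q_{s,t}g(x)-R_{s,t}g(x)|\le Ks^{-0.03}+q_{s,t'}(x+\Delta)-q_{s,t'}(x-\Delta).$$

If $x\le s^{0.47}$, the last difference is at most $q_{s,2s}(2s^{0.47})$. Its annealed mean is $O(s^{-0.03})$. By the Borel–Cantelli lemma, it is at most $s^{-1/100}$ for all large dyadic $s$.

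If $x>s^{0.47}$, start from $x-\Delta$ and add the drift $2\Delta/\ell$ during $[s,s+\ell]$. This changes the law by $O(\Delta/\sqrt\ell)=O(s^{-0.05})$ in total variation. The new path coincides after time $s+\ell$ with the path from $x+\Delta$. Before that time, killing of either path has negligible probability. So the difference is $O(s^{-0.05})$.

**Step 2.** For $x,x'\le s^{1/2+\varepsilon/16}$ and $y,y'\le t^{1/2}s^{\varepsilon/16}$, Lemma 3.3 gives
$$\kappa_{s,t}(x,y)\kappa_{s,t}(x',y')=\big(1+O(s^{-\varepsilon/8})\big)\kappa_{s,t}(x,y')\kappa_{s,t}(x',y).$$
Integrate against $g(y)\,dy\,dy'\,\nu_s(dx')$. The omitted ranges contribute negligible amounts, by Lemma 3.1 and (3.3). Use $\nu_sR_{s,t}=(p_t/p_s)\nu_t$ and divide by $p_t/p_s$, which is only polynomially small by (2.5). Up to a negligible term, this gives
$$R_{s,t}g(x)=\big(1+O(s^{-\varepsilon/8})\big)q_{s,t}(x)\nu_t(g).\qquad∎$$

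**Proposition 4.2.** There are $c_0>0$ and nondecreasing functions $h_k\ge0$ on $[0,\infty)$, positive for large arguments, with the following property. For all $0\le k\le n$ with $n\ge1$ and all $x\ge0$, writing $z=1+k+x^2$,
$$h_k(x)\le Kz^{\gamma+1/10},\qquad\Big|\frac{Q_{k,n}g(x)}{p_n}-h_k(x)\nu_n(g)\Big|\le Kz^{\gamma+1/10}n^{-c_0}\|g\|.$$

*Proof.* By linearity we may assume $g\ge0$ and $\|g\|\le1$. Put $\varepsilon=1/(1000\gamma)$ and
$$t_i=2^{\lceil(1+\varepsilon)^i\rceil},\qquad\delta_i=t_i^{-\varepsilon/8}.\tag{4.1}$$
For large $i$, (2.5) gives
$$t_i^{-1/100}p_{t_i}\le\delta_i\,p_{t_{i+3}}.\tag{4.2}$$

Let $i_0$ be the least index, above a threshold depending only on the environment, such that $k\le t_{i_0}$ and $x\le\frac12t_{i_0}^{1/2+\varepsilon/16}$. Write $\mu_n(g)=Q_{k,n}g(x)$ and $b_i=\mu_{t_i}(1)/p_{t_i}$.

For $i\ge i_0$, the mass of $\mu_{t_i}$ above $t_i^{1/2+\varepsilon/16}$ is negligible, uniformly in $(k,x)$. Integrating Lemma 4.1 against $\mu_{t_i}$, we get for $t_{i+1}\le n\le t_{i+2}$
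$$\mu_n(g)=(1+O(\delta_i))\,\mu_{t_i}(q_{t_i,n})\,\nu_n(g)+O(t_i^{-1/100})\,p_{t_i}(1+b_i).\tag{4.3}$$
Comparing with the case $g=1$ gives
$$\mu_n(g)=(1+O(\delta_i))\,\mu_n(1)\,\nu_n(g)+O(t_i^{-1/100})\,p_{t_i}(1+b_i).\tag{4.4}$$

Now let $i>i_0$. Apply (4.4), with index $i-1$ and at time $t_i$, to the function $q_{t_i,n}$. This function is monotone, so its norm is at most $2$, and $\nu_{t_i}(q_{t_i,n})=p_n/p_{t_i}$. Inserting the result in (4.3) and using (4.2), we obtain
$$\frac{\mu_n(g)}{p_n}=b_i\nu_n(g)+O(\delta_{i-1})(1+b_{i-1}+b_i),\qquad t_{i+1}\le n\le t_{i+2}.\tag{4.5}$$

In particular $b_{i+1}=b_i+O(\delta_{i-1})(1+b_{i-1}+b_i)$. Since $\sum_{j\ge i}\delta_j=O(\delta_i)$, the sequence $(b_i)$ is bounded by $K\beta$, where $\beta=1+b_{i_0}+b_{i_0+1}$. It converges to a limit $h_k(x)$, which is nondecreasing in $x$, and
$$|b_i-h_k(x)|\le K\delta_{i-1}\beta\qquad(i>i_0).\tag{4.6}$$

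We have $t_{i_0+2}\le Kz^{1+4\varepsilon}$, so $\beta\le3/p_{t_{i_0+2}}\le Kz^{\gamma+1/20}$. For $n\ge t_{i_0+2}$, the required bounds follow from (4.5) and (4.6), with $c_0=\varepsilon/10$. For $n<t_{i_0+2}$, both $1/p_n$ and $h_k(x)$ are at most $Kz^{\gamma+1/20}\le Kz^{\gamma+1/10}n^{-c_0}$.

It remains to prove positivity. Start at time $s=t_i$, with $i$ large, from $x=\frac12s^{1/2+\varepsilon/16}$, and put $t=t_{i+1}$. By monotonicity and (3.3),
$$q_{s,t}(x)\ge\tfrac12\nu_s(q_{s,t})=p_t/(2p_s).$$
Lemma 4.1 then gives $b_{i+1}\ge b_i/4\ge1/4$, so $\beta\le9b_{i+1}$. By (4.6), $h_s(x)\ge b_{i+1}/2>0$ if $i$ is large enough.

Finally, a walk started high enough at a time $k\le s$ is alive and above $x$ at time $s$ with positive probability. Hence $h_k$ is positive for large arguments. ∎

Since $\pi_n=\int_0^\infty e^{-x}Q_{0,n}1(x)\,dx$, the proposition yields
$$\pi_n/p_n=a_\xi+O(n^{-c_0}),\qquad a_\xi=\int_0^\infty e^{-x}h_0(x)\,dx\in(0,\infty).\tag{4.7}$$

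The next lemma shows that surviving paths keep away from the wall.

**Lemma 4.3.** Fix $L>0$, and let $\tau=\inf\{j:L+Y_j<0\}$. For $4\le k\le n$,
$$\mathbb P_\xi\big(\tau>n,\ L+Y_j\le j^{1/4}\text{ for some }j\in[k,n]\big)\le Kk^{-1/8}p_n.$$

*Proof.* Let $N\in(k/2,n]$ be dyadic, and put $N'=\min(2N,n)$. Let $E_N$ be the event
$$0\le\min_{N\le j\le N'}(L+Y_j)\le(2N)^{1/4}.$$
Condition on all the steps except those that make up $Y_N-Y_{N/2}$. By the Berry–Esseen theorem, $E_N$ then has probability $O(N^{-1/4})$.

Apply Proposition 4.2 on $[N',n]$ and on $[0,N/2]$, and use Lemma 3.1. This gives
$$\begin{aligned}\mathbb P_\xi(\tau>n,E_N)&\le Kp_n\,\mathbb E_\xi\big[(N+Y_{N'}^2)^{\gamma+1/10};\ \tau>N/2,\ E_N\big]\\&\le Kp_nN^{1/10-1/4+o(1)}.\end{aligned}$$
Summing over $N$ proves the lemma. ∎

## 5. Proofs of Theorems 2.2, 2.3 and 2.4

### 5.1. Proof of Theorem 2.2

Fix $L>0$ and $g$ with $\|g\|\le1$. Call $u$ alive if $L+V(u_j)\ge0$ for all $j\le|u|$. Set
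$$W_n^L(g)=\sum_{u\in\mathbb T_n\text{ alive}}e^{-V(u)}g(L+V(u)),\qquad D_k^L=W_k^L(h_k).$$
The variables $D_k^L$ take the place of the truncated derivative martingale.

Remove from $W_n^L(g)$ the particles with $L+V(u_j)\le j^{1/4}$ for some $j\in[k,n]$. By (2.1) and Lemma 4.3, this changes the sum, and its conditional mean given $\mathscr F_k$, by at most $Kk^{-1/8}p_n$ in $L^1$. Lemma 3.4 applies to what remains, with $b=k^{1/4}-L$.

Moreover $\mathbb E_\xi(W_n^L(g)\mid\mathscr F_k)=W_k^L(Q_{k,n}g)$. So Proposition 4.2 and Lemma 3.1 give
$$\mathbb E_\xi\Big|\frac{W_n^L(g)}{p_n}-D_k^L\nu_n(g)\Big|\le K\Big(k^{-1/8}+\frac n{p_n}e^{-(1-1/\alpha)k^{1/4}}+k^{\gamma+1}n^{-c_0}\Big).\tag{5.1}$$
If $k\asymp n^\eta$ with $\eta=c_0/(2\gamma+2)$, the right side is $O(k^{-1/8})$.

Take $g=1$ and use (5.1) twice with the same $n$. We find $\mathbb E_\xi|D_{k'}^L-D_k^L|\le Kk^{-1/8}$ for $k\le k'\le2k$. Hence $D_k^L$ converges in $L^1$ to a limit $D^L$, at rate $k^{-1/8}$. With $c=\eta/8<1/100$, we conclude that
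$$\mathbb E_\xi\big|W_n^L(g)/p_n-D^L\nu_n(g)\big|\le Kn^{-c},\qquad\mathbb E_\xi D^L=h_0(L).$$

On $\{\inf V\ge-L\}$ we have $W_n(g)=W_n^L(g(\cdot-L))$. Define $D=D^L/a_\xi$ on this event; the case $g=1$ shows that the definition is consistent in $L$. Then (2.6) follows from (4.7) and the last estimate in (3.3).

It remains to identify $\{D>0\}$. Since $W_n\ge W_n^L(1)$, we have $D\ge D^L/a_\xi$. Hence $r(\xi):=\mathbb P_\xi(D=0)<1$ a.s. By Proposition 4.2, $\pi_{n-k}(T^k\xi)/\pi_n(\xi)$ has a positive limit for each $k$. So $D>0$ as soon as the corresponding limit is positive for one subtree rooted in generation $k$. On $\mathcal S$ this gives
$$\mathbb P_\xi(D=0\mid\mathscr F_k)\le r(T^k\xi).$$
The left side tends to $\mathbf 1_{\{D=0\}}$, while $\liminf_kr(T^k\xi)<1$ by the ergodic theorem. Thus $D>0$ on $\mathcal S$. Clearly $D=0$ off $\mathcal S$. ∎

### 5.2. Proof of Theorem 2.3

Write $x=x_n$ and $\ell=\lfloor n^{1-c}\rfloor$. The particles with $V(u)<x/2$ make a negligible contribution in $L^1$, by the decay of $g$. By Lemma 3.1, so do those with $V(u)\ge x/2$ and $V(u_j)<x/4$ for some $j\ge n-\ell$.

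By Lemma 3.4, we may therefore replace $W_n(g(\cdot-x))$ by its conditional mean given $\mathscr F_{n-\ell}$. By Lemma 3.2, this mean is $W_{n-\ell}(\tilde g)$, where uniformly in $y$
$$\tilde g(y)=\mathbb E_\xi g(y+Y_n-Y_{n-\ell}-x)=\varphi(x-y)\int g+O(\ell^{-1/2}n^{-1/10}).$$
Since $\|\varphi(x-\cdot)\|=O(\ell^{-1/2})$, Theorem 2.2 gives
$$W_{n-\ell}(\tilde g)=D\,\pi_{n-\ell}\,\nu_{n-\ell}(\varphi(x-\cdot))\int g+O_P(\pi_{n-\ell}\,\ell^{-1/2}n^{-c}).$$
The error is $o_P(\pi_nn^{-1/2})$, because $\pi_{n-\ell}=n^{o(1)}\pi_n$.

Finally, $p_{n-\ell}\nu_{n-\ell}(\varphi(x-\cdot))-p_n\rho_n(x)$ is the density at $x$ of the Brownian paths first killed during $[n-\ell,n]$. It is negligible, by the strong Markov property at the killing time. We conclude with (4.7) and the bound on $\rho_n$ in (3.3). ∎

### 5.3. Proofs of Theorem 2.4 and Corollary 2.6

We need only a rough estimate of the position of the front.

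**Lemma 5.1.** There is $A_0$ such that $\#\{u\in\mathbb T_n:V(u)\le A_0\ln n\}\to\infty$ in $\mathbb P$-probability on $\mathcal S$.

*Proof.* Put $k=\lfloor n/2\rfloor$ and $\ell=n-k$. The reversed walk $\check Y_j=Y_{n-j}-Y_n$, $j\le\ell$, is a walk in an i.i.d. environment with the same $\sigma$ and $\sigma_e$. So Proposition 4.2 applies to it, in law.

By Brownian scaling, $\nu_n$ rescaled by $\sqrt n$ has the law of $\nu_1^{0,1/\sqrt n}$, which converges to $\nu_1^{0,0}$. Hence the rescaled measures are tight in $(0,\infty)$. On compact subsets of $(0,\infty)$, their densities are bounded below in probability.

Fix $\delta>0$. Proposition 4.2 and the pigeonhole principle give $\eta>0$ with the following property. For large $n$, with $\mathbb P$-probability at least $1-\delta$, there is an integer $x\in[\eta\sqrt n,\sqrt n/\eta]$ such that
$$\mathbb P_\xi\Big(\min_{j\le\ell}\check Y_j\ge-\ln n,\ \check Y_\ell\in[x,x+1]\Big)\ge n^{-\gamma-1}.$$

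Let $b=A'\ln n$, where $A'$ is a large constant. Let $\Sigma$ be the sum of $e^{-V(u)}$ over the $u\in\mathbb T_n$ such that
$$V(u_k)\in x+b+\ln n+[1,2],\qquad V(u_k)-V(u)\in[x,x+1],\qquad\min_{k\le j\le n}V(u_j)\ge V(u)-\ln n.$$
These particles satisfy $V(u)\le b+\ln n+2$, and $V(u_j)\ge b$ for $k\le j\le n$.

By Theorem 2.3 at time $k$, we have $\mathbb E_\xi(\Sigma\mid\mathscr F_k)\ge2n^{-2\gamma-2}$ on $\mathcal S$, outside an event of probability $\delta+o(1)$. If $A'$ is large in terms of $\gamma$ and $\alpha$, Lemma 3.4 shows that $\Sigma\ge n^{-2\gamma-2}$ there, up to probability $o(1)$. The number of these particles is at least $e^b\Sigma$, which then tends to infinity. ∎

*Proof of Theorem 2.4.* Let $F_n(y)=\mathbb E_\xi\exp(-\sum_{u\in\mathbb T_n}f(V(u)-y))$. This function is nonincreasing, and $1-F_n(y)\le Ce^y$. Define
$$y_n=n\wedge\inf\{y:F_n(y)\le\mathbb E_\xi e^{-D}\}.$$
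Put $A=A_0+1$. By Lemma 5.1, $F_n(A\ln n)$ converges in probability to $\mathbb P_\xi(\mathcal S^c)<\mathbb E_\xi e^{-D}$. Hence $\mathbb P(y_n\le A\ln n)\to1$.

It is therefore enough to fix the environment and prove convergence along the integers $n$ with $y_n\le A\ln n$. For such $n$, when $n$ is large,
$$F_n(y_n+y)\le\mathbb E_\xi e^{-D}\le F_n(y_n-y)\qquad(y>0).\tag{5.2}$$

For $k\le n$, define
$$\Psi_k(x)=1-\mathbb E_{T^k\xi}\exp\Big(-\sum_{u\in\mathbb T_{n-k}}f(x+V(u)-y_n)\Big),\qquad g_k(x)=e^x\Psi_k(x).$$
The function $\Psi_k$ is nonincreasing, and $g_k\le Cn^A$. The branching property gives
$$F_n(y_n+y)=\mathbb E_\xi\prod_{v\in\mathbb T_k}\big(1-\Psi_k(V(v)-y)\big).\tag{5.3}$$
From height $x$, some descendant goes below $0$ with probability at most $e^{-x}$. A union bound over the other descendants and (2.1) therefore give
$$g_k\le1+Q_{k,t}g_t\qquad(k\le t\le n).\tag{5.4}$$

**Step 1. Choice of an intermediate generation.** Fix an integer $J>5A/c$. Take $\varepsilon\in(0,1/300)$ with $(1+\varepsilon)^{J+2}<2$, and define the times (4.1) with this $\varepsilon$. For large $n$, the interval $[\sqrt n,n]$ contains $J+1$ consecutive such times, say $s_0<\dots<s_J$.

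Let $\bar g_t=g_t\mathbf 1_{(-\infty,\,t^{1/2+\varepsilon/16}]}$ and $G_t=\sup\bar g_t$. Since $\Psi_t$ is monotone, $\|\bar g_t\|\le8G_t$. Here we use the smaller norm allowed by (2.3). In what follows, $g_t-\bar g_t$ makes only negligible contributions, by Lemma 3.1 and the bound $g_t\le Cn^A$.

For $s=s_{j-1}$ and $t=s_j$, (5.4) and Lemma 4.1 give
$$G_s\le2+2\nu_t(\bar g_t)+Ks^{-1/100}G_t.$$
We claim that, for large $n$, some $N\in\{s_1,\dots,s_J\}$ satisfies
$$G_N\le N^{c/2}\nu_N(\bar g_N).\tag{5.5}$$

Suppose that this fails along a subsequence. Then $G_{s_{j-1}}\le2+n^{-c/5}G_{s_j}$ for each $j$, so $G_{s_0}\le3$. It follows that
$$\sum_{v\in\mathbb T_{s_0}}\Psi_{s_0}(V(v)-1)\le3eW_{s_0}+o_P(1)=o_P(1).$$
By (5.3), $F_n(y_n+1)\to1$. This contradicts (5.2).

**Step 2. The sum over that generation.** Put $I_n=\pi_N\nu_N(\bar g_N)$. By Theorem 2.2, (3.3) and (5.5), for each fixed $y$,
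$$\sum_{v\in\mathbb T_N}\Psi_N(V(v)-y)=e^yI_n\big(D+o_P(1)\big)+o_P(1).\tag{5.6}$$
The sequence $I_n$ is bounded. Otherwise (5.3) would give $\limsup F_n(y_n-1)\le\mathbb P_\xi(D=0)$ along a subsequence, again contradicting (5.2).

**Step 3. No single particle matters.** We show that, whenever $k\le N$ and $k\to\infty$,
$$\max_{v\in\mathbb T_k}\Psi_k(V(v)-y)=o_P(1).\tag{5.7}$$
By (5.4), Proposition 4.2, (5.5) and the boundedness of $I_n$,
$$g_k(x)\le K(1+k+x^2)^{\gamma+1/10}\qquad(0\le x\le\sqrt N).$$
Also $g_k\le1$ on $(-\infty,0)$. In particular $\Psi_k(k^{1/5}-y)\to0$, which handles the particles with $V(v)\ge k^{1/5}$.

The sum over the other particles is at most $Kk^{\gamma+1/10}W_k(\mathbf 1_{(-\infty,k^{1/5}]})$. By Lemma 4.3 with $n=k$, it is $O_P(k^{1/10-1/8+o(1)})$. This proves (5.7).

**Step 4. Conclusion.** Consider a subsequence along which $I_n\to I$. By (5.6) and (5.7),
$$\prod_{v\in\mathbb T_N}\big(1-\Psi_N(V(v)-y)\big)\longrightarrow\exp(-e^yID)\quad\text{in }L^1(\mathbb P_\xi).\tag{5.8}$$
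Letting $y\downarrow0$ in (5.2) gives $\mathbb E_\xi e^{-ID}=\mathbb E_\xi e^{-D}$, so $I=1$. The theorem follows from (5.3). ∎

*Proof of Corollary 2.6.* Take $f(x)=e^{-bx}$. Then Theorem 2.4 is the convergence of Laplace transforms required in part 1.

For part 2, let $k=k_n$. For $v\in\mathbb T_k$, let $\zeta_v$ be the sum of $e^{-b(V(u)-y_n)}$ over the descendants $u\in\mathbb T_n$ of $v$. Given $\mathscr F_k$, these variables are independent, and by (5.7) they form a null array. Conditioning (5.8) on $\mathscr F_k$ shows that the conditional Laplace transform of their sum tends to $\exp(-t^{1/b}D)$ in probability.

Apply the convergence theorem for null arrays [18, Chapter 15] along almost surely convergent subsequences. The ranked $\zeta_v$ and their sum converge jointly to the ranked jumps and the value of a $1/b$-stable subordinator run for time $D$. On $\{D>0\}$, the normalised jumps have law $\mathrm{PD}(1/b,0)$. ∎

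## 6. Fluctuations of the norming sequence

We now prove Theorem 2.1, and let the environment be random again. Part 1 is (4.7).

For part 3, the rescaled $\nu_n$ has the law of $\nu_1^{0,1/\sqrt n}$, which converges to $\nu_1^{0,0}$ by Section 3.2. If $\sigma_e=0$, this is the Rayleigh law by the reflection principle. If $\sigma_e>0$, it dominates $\mathcal N(\omega_1,\sigma^2)$ and $\omega_1$ is unbounded, so it cannot be deterministic.

It remains to prove part 2.

**Step 1. A stationary sequence.** Put $\lambda(s,t)=\nu_s^{0,0}(q_{s,t})$ and $\chi_i=-\ln\lambda(2^i,2^{i+1})$ for $i\in\mathbb Z$. The Markov property gives $\lambda(r,s)\lambda(s,t)=\lambda(r,t)$. By scaling, $(\chi_i)$ is a stationary function of the i.i.d. rescaled increments of $\omega$ on the dyadic intervals, which we call blocks.

By (3.2) and (3.3), the laws $\nu_s$ and $\nu_s^{0,0}$ differ by $O(s^{-1/4})$ in total variation. Since $p_{2s}/p_s=s^{o(1)}$, it follows that $\lambda(s,2s)=(1+O(s^{-1/5}))\,p_{2s}/p_s$. Hence
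$$H_j:=\chi_0+\dots+\chi_{j-1}=-\ln p_{2^j}+O(1)\quad\text{a.s.}\tag{6.1}$$

**Step 2. Weak dependence.** For $s=2^{-j}$ with $j\ge1$, let $\chi^{(j)}=-\ln\nu_1^{s,0}(q_{1,2})$. This variable depends on $j+1$ blocks only. Put $M=1+\sup_{[0,2]}|\omega|$.

The law $\nu_1^{0,0}$ is a mixture $\int\nu_1^{s,x}\tilde\nu(dx)$, where $\tilde\nu\le\nu_s^{0,0}/\lambda(s,1)$. By (3.2) and the domination of the free Gaussian law,$$0\le\chi_0\le\chi^{(j)}\le CM^2.$$
So these variables have all moments. By (6.1), (2.5) and the ergodic theorem, $\mathbb E\chi_0=\gamma\ln2$.

Next, $\nu_1^{s,0}$ is dominated by $\nu_1^{s,3M}$, and the survival probability from $3M$ is bounded below. Hence $\int e^y\nu_1^{s,0}(dy)\le Ce^{5M}$, and the same bound holds for $s=0$. With (3.2), this shows that for large $j$ and $x\le s^{1/4}$, the laws $\nu_1^{s,x}$ and $\nu_1^{s,0}$ differ by at most $Cs^{1/4}e^{5M}$ in total variation. By scaling, it also gives
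$$\tilde\nu((s^{1/4},\infty))\le C\exp\big(5M'+\chi_{-j}+\dots+\chi_{-1}-2^{j/4}\big),$$
where $M'$ has the law of $M$.

The variables $M,M',\chi_{-j},\dots,\chi_{-1}$ are all at most $j^{1/3}$, outside an event whose probability decays faster than any power of $j$. When they are,
$$\chi^{(j)}-\chi_0\le e^{\chi^{(j)}}\big(e^{-\chi_0}-e^{-\chi^{(j)}}\big)\le Ce^{Cj^{2/3}}2^{-j/4}.$$
Therefore $\sum_j\|\chi_0-\chi^{(j)}\|_{L^2}<\infty$.

This is the hypothesis of the central limit theorem for functions of an i.i.d. sequence [8, Theorem 21.1]. That theorem gives $\operatorname{Var}(H_j)/j\to v$ for some $v\ge0$. If $v>0$, it also gives $(H_j-j\gamma\ln2)/\sqrt j\to\mathcal N(0,v)$ in law.

**Step 3. The variance is positive.** Replace $\omega_r$ by $\omega_r+a(\sqrt r-1)_+$, and let $\Lambda_j(a)$ be the resulting mean of $H_j$. By Prékopa's theorem, the survival probability is log-concave in $a$. So $\Lambda_j$ is convex.

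Since $\nu_1^{0,0}$ dominates the law of $U_1$, the perturbed value of $\lambda(1,2^j)$ is at least
$$\mathbb P_\xi\big(U_r+a(\sqrt r-1)\ge0\text{ for }1\le r\le2^j\big).$$
Apply the FKG inequality over the dyadic intervals, and use $\sqrt r-1\ge\sqrt r/2$ for $r\ge4$. For $a\ge0$ this gives
$$\Lambda_j(a)\le2e(0)+j\,e(a),\qquad e(a)=\mathbb E\Big[-\ln\mathbb P_\xi\Big(\min_{[1,2]}U\ge-a/2\Big)\Big].$$
We have $e(0)\le C\,\mathbb EM^2<\infty$, and $e(a)\to0$ as $a\to\infty$ by dominated convergence. Since $\Lambda_j(0)=j\gamma\ln2$, convexity yields $\Lambda_j'(0)\le-c'j$ for some $c'>0$ and all large $j$.

By the Cameron–Martin formula,
$$\Lambda_j'(0)=\operatorname{Cov}\Big(H_j,\int_1^{2^j}\frac{d\omega_r}{2\sigma_e^2\sqrt r}\Big).$$
The integral has variance $j\ln2/(4\sigma_e^2)$. The Cauchy–Schwarz inequality therefore gives $v>0$.

Finally, let $2^j\le n<2^{j+1}$. By (4.7), (6.1) and the monotonicity of $p_t$, the variables $\ln\pi_n+H_j$ are tight. Part 2 follows, with limit variance $v/\ln2$. ∎
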